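\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\sy}{s_{\mathrm{YY}}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\DeclareMathOperator*{\av}{av}

\begin{document}

\title[Relaxation of the infinite $q$-boson system]
{Relaxation of the infinite $q$-boson system}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the $q$-boson system on $\mathbb{Z}$, started from any periodic Fock state, converges locally to its generalized Gibbs state as $t\to\infty$. This holds for all $0<q<1$, in infinite volume and without time averaging. For general clustering initial states and non-resonant Hamiltonians of the $q$-boson hierarchy, we prove that every limit state maximizes the entropy at the given values of the conserved charges, and that the entanglement entropy per site tends to the Yang-Yang entropy.
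\end{abstract}

\maketitle

\section{Introduction}
The $q$-boson model is an integrable lattice version of the repulsive delta Bose gas \cite{BIK}, with Hall-Littlewood functions as its Bethe wave functions \cite{T}. Van Diejen and Emsiz diagonalized its hierarchy of Hamiltonians on the infinite lattice and determined the large-time behavior of finitely many particles \cite{DE}. At positive density the particles never separate, and scattering theory has to be replaced by statistical mechanics. It is expected that an integrable system then relaxes locally to a \emph{generalized Gibbs state}, i.e. to a state of maximal entropy given all conserved charges \cite{RDYO}.

This is known for free particles \cite{LR,CDEO,GEF}, and for the Rule 54 cellular automaton started from special states \cite{KBP} (cf. \cite{JPT} for the general problem of approach to equilibrium in infinite volume, and \cite{X} for a perturbed XX chain on finite rings). Pozsgay proposed the $q$-boson model as a test case with genuine interaction and predicted the limit for Fock initial states \cite{P}. He and Eisler confirmed this for occupation probabilities and homogeneous Fock states at $q=0$, where the model maps onto the XX chain \cite{P,PE}. Recent derivations of hydrodynamic equations for the classical Toda lattice \cite{AN} and the quantum Calogero model \cite{BE} concern the conserved densities. We know of no earlier proof of relaxation in infinite volume for a quantum lattice Hamiltonian with a rapidity-dependent scattering shift.

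Here we give such a proof for the $q$-boson system with $0<q<1$. The results, stated in Section \ref{sec3}, include Pozsgay's prediction for all periodic Fock states and all bounded local observables. They also give the equality of the stationary entanglement entropy and the Yang-Yang entropy \cite{YY}, which underlies the work of Alba and Calabrese \cite{AC}. No overlap formula or pair structure is required of the initial state.

The proof is a computation of entropy. Section \ref{sec4} shows that cutting the chain in two is, on the spectral side, a superposition of free-fermion operators of small total weight. Section \ref{sec5} shows that narrow bands of rapidities carry maximal entropy already in the initial state. Section \ref{sec6} shows that the dynamics moves these bands into intervals of the lattice. The phase space picture behind the last step comes from generalized hydrodynamics \cite{BCDF,CDY,DSY,DH}. Other borrowed ideas are credited where they are used.

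\section{The infinite $q$-boson system at positive density}\label{sec2}
Fix $0<q<1$ and let $[m]:=(1-q^m)/(1-q)$. Each site $l\in\mathbb{Z}$ carries an occupation number $m_l\geq0$ and a bounded annihilation operator $\beta_l|m\rangle=[m]^{1/2}|m-1\rangle$. The Hamiltonian is
\begin{equation}
\mathrm{H}_q=\sum_{l\in\mathbb{Z}}(a_l+a_l^*),\qquad a_l:=\beta_{l+1}^*\beta_l .
\end{equation}
For $I\subset\mathbb{Z}$, let $\HH_I$ be the Hilbert space with an orthonormal basis $|\lambda\rangle$ labeled by the finite configurations $\lambda_1\geq\dots\geq\lambda_n$ in $I$. We embed $\HH_I$ in $\HH_{\mathbb{Z}}$ by leaving the other sites empty.

Let $\T:=\mathbb{R}/2\pi\mathbb{Z}$, $z:=e^{i\xi}$ and $\hh:=L^2(\T)$. Integrals and convolutions on $\T$ refer to the Haar measure of mass one. The fermionic Fock space over a Hilbert space $\kk$ is denoted by $F(\kk)$, its creation and annihilation operators by $\psi^*(f)$ and $\psi(f)$ (either one by $\psi^\#(f)$), and second quantization by $\Gamma$ and $\dG$. Put
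\begin{equation*}
\theta(\xi):=\sum_{k\geq1}\frac{q^k}{k}\sin k\xi,\qquad K:=1+2\theta'=\frac{1-q^2}{|1-qz|^2}>0 .
\end{equation*}
In antisymmetric form, the Plancherel theorem of \cite[Secs.~6, 7]{DE} says that the \emph{Bethe transform}
\begin{equation}\label{bethe}
|\lambda\rangle\mapsto\prod_l([m_l]!)^{-1/2}\sum_{\sigma\in S_n}\mathrm{sign}(\sigma)\,
\sigma\Bigl(z^\lambda\prod_{i<j}z_ie^{i\theta(\xi_i-\xi_j)}\Bigr)
\end{equation}
is unitary from $\HH_{\mathbb{Z}}$ onto $F(\hh)$. Here $z_ie^{i\theta(\xi_i-\xi_j)}=(z_i-qz_j)/|z_i-qz_j|$, and $n$-particle functions have squared norm $\frac1{n!}\int|\cdot|^2$. We identify the two spaces from now on.

The \emph{charges} are the operators $Q(f):=\dG(f)=\int f\,d\mu$, where $\mu:=\sum_j\delta_{\xi_j}$. In particular $\mathrm{H}_q=Q(2\cos\xi)$. By \cite[Eq.~(3.2), Cor.~5.1]{DE}, the operator $\prod_j(1+sz_j)$ is the ordered product over $l$ of $\sum_m(sa_l)^m/[m]!$. Only connected terms survive in its logarithm. Hence, for $k\geq1$, $Q(z^k)$ is the sum of the translates of a bounded density that acts on $k+1$ consecutive sites and is homogeneous of degree $k$ in the $a_l$.

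A \emph{state} $\omega$ is a consistent family of density matrices $\omega_I$ on $\HH_I$, with $I$ a finite interval. All our states are periodic, with finite particle density $\nu$. The \emph{root density} $\rho$ and the \emph{mean entropy} are defined by
\begin{equation*}
\int f\rho:=\lim_{\ell\to\infty}\ell^{-1}\omega_{[0,\ell)}(Q(f)),\qquad
s(\omega):=\lim_{\ell\to\infty}\ell^{-1}S(\omega_{[0,\ell)}),
\end{equation*}
where $S$ is the von Neumann entropy. Thus $\rho$ is a positive measure of mass $\nu$ whose Fourier coefficients are the mean charge densities. We call $\omega$ a \emph{generalized Gibbs state} if no state with the same root density has larger mean entropy. With $h(x):=-x\log x-(1-x)\log(1-x)$, we set
\begin{equation}
w:=1+K*\rho,\qquad \nn:=\rho/w,\qquad \sy(\rho):=\int w\,h(\nn).
\end{equation}

Let $\varepsilon\neq0$ be a real trigonometric polynomial of mean zero. The Hamiltonian $Q(\varepsilon)$ is a bounded interaction of finite range. It therefore generates a dynamics $\omega\mapsto\omega^t$ in infinite volume that obeys a Lieb-Robinson bound \cite{NSY}. This dynamics preserves the period and, since the charges commute, the root density. The \emph{effective velocity} $v$ is defined by
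\begin{equation}\label{veff}
\mathcal{L}v=-\varepsilon',\qquad \mathcal{L}g:=wg-K*(\rho g).
\end{equation}
Evaluation at a maximum of $|g|$ gives $\|g\|_\infty\leq\|\mathcal{L}g\|_\infty$. So $\mathcal{L}$ is invertible on $C^1(\T)$ by the Fredholm alternative. The function $v$ is real analytic, and it is nonconstant because $\mathcal{L}1=1$.

A state $\omega$ will be called \emph{clustering} if, for some constant $C$,
\begin{itemize}
\item[(i)] the occupation numbers have finite moments of all orders;
\item[(ii)] $|\omega(AB)-\omega(A)\omega(B)|\leq Ce^{-d/C}\|A\|\|B\|$ for $A$ and $B$ supported in intervals at distance $d$;
\item[(iii)] for any three consecutive intervals, $\omega_{I\cup I'\cup I''}\leq C\sigma\otimes\sigma'\otimes\sigma''$ with suitable density matrices $\sigma,\sigma',\sigma''$.
\end{itemize}
Periodic product states satisfying (i) are clustering. If the occupation numbers are bounded, so are periodic products over blocks, injective matrix product states, and Gibbs states of finite range interactions \cite{A}.

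\section{Relaxation}\label{sec3}
The following bound is proven in Subsection \ref{upper}.

\begin{proposition}[Yang-Yang bound]\label{yy:prp}
Every state $\sigma$ with root density $\rho$ satisfies $\rho\leq w$ and $s(\sigma)\leq\sy(\rho)$.
\end{proposition}

The main theorem says that the dynamics saturates this bound.

\begin{theorem}[Relaxation to generalized Gibbs states]\label{main:thm}
Let $\omega$ be a clustering state with root density $\rho$. There is a null set $\mathcal{N}\subset\T^2$, depending only on $\omega$ and $q$, with the following property. Suppose that $Q(\varepsilon)$ is non-resonant, in the sense that
\begin{equation}\label{nr}
\{v(\xi)\mid(\xi,\xi')\in\mathcal{N},\ \xi\neq\xi',\ v(\xi)=v(\xi')\}\quad\text{has measure zero.}
\end{equation}
Then every sequence $t\to\infty$ has a subsequence along which $\omega^t$ converges in trace norm on all finite intervals. Every limit is a generalized Gibbs state with root density $\rho$ and mean entropy $\sy(\rho)$. Moreover,
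\begin{equation}\label{ent}
\lim_{t\to\infty}\ell_t^{-1}S(\omega^t_{[0,\ell_t)})=\sy(\rho)
\qquad\text{whenever }\ell_t\to\infty\text{ and }\ell_t/t\to0 .
\end{equation}
\end{theorem}

\begin{corollary}[Generic Hamiltonians]\label{generic:cor}
For every clustering state there is a $d_0$ such that, for each $d\geq d_0$, the conclusions of Theorem \ref{main:thm} hold for Lebesgue almost every $\varepsilon$ of degree at most $d$.

If $\mathcal{L}^{-1}z$ is injective on $\T$, one may take $d_0=1$. The conclusions then hold for $\sum_l(e^{i\phi}a_l+e^{-i\phi}a_l^*)$ at almost every flux $\phi$. This is the case if $q$ is small given $\nu$. It is also the case if, given $q$, the measure $\rho$ is weakly close to a constant (e.g. at low density).
\end{corollary}
\begin{proof}
Approximating $\mathcal{L}z$ in $C^1$ gives a trigonometric polynomial $f$, of degree $d_0$ say, such that $\mathcal{L}^{-1}f$ is injective. For $d\geq d_0$ the velocities $v$ therefore separate the points of $\T$. Consequently the triples $(\xi,\xi',\varepsilon)$ with $\xi\neq\xi'$ and $v(\xi)=v(\xi')$ form a vector bundle of rank $2d-1$ over the complement of the diagonal in $\T^2$. Its part above $\mathcal{N}$ is a null set in a manifold of dimension $2d+1$. The image of this part under the smooth map to $(\varepsilon,v(\xi))\in\mathbb{R}^{2d+1}$ is null as well, and Fubini's theorem gives \eqref{nr} for almost every $\varepsilon$.

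Finally, $\mathcal{L}$ depends norm continuously on $q\in[0,1)$ and on $\rho$ in the weak topology. If $q=0$ or if $\rho$ is constant, then $\mathcal{L}^{-1}z$ is an affine function of $z$.
\end{proof}

For Fock states there are no exceptional parameters and the limit is explicit.

\begin{corollary}[Fock states]\label{fock:cor}
Let $\omega$ be a periodic Fock state $\bigotimes_l|m_l\rangle$, or any clustering state that is diagonal in the occupation numbers. Let $0<q<1$ and let the dynamics be generated by $\mathrm{H}_q$. Then for every finite interval $I$, in trace norm,
\begin{equation}\label{geom}
\lim_{t\to\infty}\omega^t_I=\bigotimes_{l\in I}\ \sum_{m\geq0}\frac{\nu^m}{(1+\nu)^{m+1}}\,|m\rangle\langle m| .
\end{equation}
\end{corollary}
\begin{proof}
For $k\neq0$ the density of $Q(z^k)$ has zero diagonal, so $\rho=\nu$ is constant. Corollary \ref{generic:cor} thus applies to some flux $\phi$. The gauge transformation $\exp(i\phi\sum_llm_l)$ removes the flux and fixes $\omega$. Hence every limit state $\sigma$ for $\mathrm{H}_q$ has density $\nu$ and mean entropy $s_0:=(1+\nu)\log(1+\nu)-\nu\log\nu$. By subadditivity $S(\sigma_I)\geq|I|s_0$ if $|I|$ is a multiple of the period. The right-hand side of \eqref{geom} is the only density matrix with mean particle number $\nu|I|$ whose entropy is this large.
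\end{proof}

Formula \eqref{geom} is the prediction of \cite[Sec.~4]{P}. It includes the restoration of translation invariance conjectured there. For instance, $|\cdots1111\cdots\rangle$ and $|\cdots2020\cdots\rangle$ have the same limit.

\begin{remark}
Some hypothesis like \eqref{nr} is to be expected. The product of the coherent states with $\beta_l|\alpha_l\rangle=\alpha_l|\alpha_l\rangle$ and $\alpha_l=i^l\alpha$, $|\alpha|^2<1/(1-q)$, is clustering. It is stationary under $\mathrm{H}_q$ because $\alpha_{l-1}+\alpha_{l+1}=0$, so it never acquires entropy.
\end{remark}

\begin{remark}
We do not prove that the generalized Gibbs state is unique when $\rho$ is nonconstant. In that case Theorem \ref{main:thm} identifies the limit points as entropy maximizers, and gives convergence of the states only where the maximizer is unique. The proof yields no rate.
\end{remark}

In the proofs we average a clustering state with its image under $(-1)^{\sum_lm_l}$. This commutes with the dynamics, preserves $\rho$, and changes each $S(\omega_I^t)$ by at most $\log2$. Properties (i) and (iii) persist, the latter with even $\sigma,\sigma',\sigma''$. Property (ii) persists for even observables, which is all we use. So we may assume that $\omega$ is \emph{even}, and the usual entropy inequalities apply to fermionic subsystems.

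\section{Cutting the Bethe transform}\label{sec4}
Throughout, $\Lambda$ is a large parameter and $n$ is the particle number. Constants $c,C>0$ are independent of $\Lambda$. Mixed states are represented by vectors with values in an auxiliary space, which is suppressed from the notation. For a signed measure $a$ on $\T$ we write
\begin{equation*}
a_0:=a(\T),\quad a_k:=\Bigl(\frac{q^k}{k}\Bigr)^{1/2}\int z^kda\quad(k\geq1),\quad |a|^2:=\sum_{k\geq0}|a_k|^2 .
\end{equation*}

\subsection{}
Let $Z$ be the projection in $\hh$ onto the $z^m$ with $|m|\leq C_0\Lambda$, where $C_0$ is a large constant.

\begin{proposition}[A priori bounds]\label{apriori:prp}
A unit vector $\Psi\in\HH_{[-\Lambda,\Lambda]}$ with $n\leq\Lambda$ satisfies
\begin{equation}\label{pauli}
\|\Psi-\Gamma(Z)\Psi\|\leq e^{-\Lambda},\qquad|\langle\Psi,Q(f)\Psi\rangle|\leq C\Lambda\|f\|_{L^1}.
\end{equation}
If $\omega$ is clustering, then $\rho$ is bounded. For trigonometric polynomials $f$ of degree at most $b\geq1$ one has
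\begin{equation}\label{var}
\omega_I\Bigl(\bigl|Q(f)-|I|\textstyle\int f\rho\bigr|^2\Bigr)\leq C\|f\|_{L^1}^2\,b(b+|I|).
\end{equation}
In particular $\bigl|\mu-|I|\rho\bigr|>R$ has probability at most $C|I|/R^2$ in $\omega_I$.
\end{proposition}
\begin{proof}
As a function of $z_1$, $\Psi$ is a Laurent polynomial of degree $O(\Lambda)$ times
$\prod_{j>1}((1-qz_j/z_1)(1-qz_1/z_j))^{-1/2}$. This product is analytic for $q^{1/2}\leq|z_1|\leq q^{-1/2}$, with modulus between $e^{-C\Lambda}$ and $e^{C\Lambda}$. A contour shift gives $\|\psi(z^m)\Psi\|\leq e^{C\Lambda-c|m|}$, and hence the first bound. The second follows from $\langle\Psi,Q(f)\Psi\rangle=\int f(\xi)\|\sum_me^{im\xi}\psi(z^m)\Psi\|^2$. Indeed, the terms with $|m|\leq C_0\Lambda$ add up to an operator of norm $O(\Lambda^{1/2})$.

For \eqref{var} we may take $b$ to be a multiple of the period. Divide $\mathbb{Z}$ into intervals $B_j$ of length $b$, and let $Q_B$ be the compression of $Q(f)$ to $\HH_B$. Each density of $Q(f)$ kills the vacuum and meets at most two of the $B_j$. Hence
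\[
Q(f)=\sum_jA_j,\qquad A_j:=Q_{B_j\cup B_{j+1}}-Q_{B_j}.
\]
The operator $A_j$ commutes with the particle number $n_j$ of $B_j\cup B_{j+1}$, and $|A_j|\leq C\|f\|_{L^1}(b+n_j)$ by \eqref{pauli}. In the interior of $I$ its mean is $b\int f\rho$, so $\rho$ is bounded. Truncate $A_j$ and $A_{j'}$ at $n_j,n_{j'}\leq b|j-j'|$. Then (i) and (ii) bound their covariance by $C\|f\|_{L^1}^2b^2(1+|j-j'|)^{-2}$. Summation gives \eqref{var}.
\end{proof}

Let $\Phi\in F(\kk)$ be a unit vector and $p$ a projection in $\kk$. Let $r_1\geq r_2\geq\cdots$ be the eigenvalues of the reduced density matrix on $F(p\kk)$, let $S(\Phi;p)$ be its entropy, and put $\tau(s):=\sum_{i>e^s}r_i$. Then $\tau(s)^{1/2}$ is the distance from $\Phi$ to the vectors of Schmidt rank at most $e^s$. With $L:=\int_0^\infty\tau=\sum r_i\log i$ we have
\begin{equation}\label{L}
L\leq S(\Phi;p)\leq L+2\log(1+L)+C .
\end{equation}
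(Use $r_i\leq1/i$, and compare $r_i$ with the weights $i^{-1}(1+\log i)^{-2}$.) Suppose that $\Phi\in\HH_{[-\Lambda,\Lambda]}^{\otimes N}\subset F(\hh^N)$. The range of $\Gamma(Z)$ has dimension $e^{O(\Lambda)}$, and so has the Fock space over $pZ\hh^N$. Applying \eqref{pauli} with all $\Lambda'\geq\Lambda$ therefore gives, for every $p$,
\begin{equation}\label{tail}
\int_{C_N\Lambda}^\infty\tau\leq C_N\bigl(1+\langle\Phi,n1_{n>\Lambda}\Phi\rangle\bigr).
\end{equation}

\subsection{}
For trace class $X$ put $\|X\|_*:=\log\det(1+|X|)\leq\|X\|_1$. Standard singular value inequalities \cite{S1} show that $\|X+Y\|_*$ and $\|XY\|_*$ are at most $\|X\|_*+\|Y\|_*$, and that $\|AXB\|_*\leq\max(1,\|A\|\|B\|)\|X\|_*$. If $T$ is a contraction and $X=\sum_js_j|f_j\rangle\langle g_j|$ is a singular value decomposition, then
\begin{equation}\label{exp}
\Gamma(T+X)=\sum_{j_1<\dots<j_r}s_{j_1}\cdots s_{j_r}\,\psi^*(f_{j_1})\cdots\psi^*(f_{j_r})\Gamma(T)\psi(g_{j_r})\cdots\psi(g_{j_1}).
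\end{equation}
In particular $\|\Gamma(T+X)\|\leq e^{\|X\|_*}$.

Let $D\geq\log\Lambda$. We say that a contraction $W:F(\kk)\to F(\kk')$ is \emph{$D$-close} to a family $\mathcal{T}$ of contractions $\kk\to\kk'$ if
\begin{equation*}
\|W-\widetilde W\|=O(\Lambda^{-20}),\qquad\widetilde W=\int\Gamma(T+X)\,d\mathsf{m}(T,X),
\end{equation*}
for a complex measure $\mathsf{m}$ of total variation at most $e^D$ on the pairs with $T\in\mathcal{T}$ and $\|X\|_*\leq D$. This notion is stable under adjoints and under tensoring with an identity. It is also stable under products, with $D=C(D_1+D_2)$.

\begin{proposition}[Transfer of observables and entropy]\label{transfer:prp}
Let $W$ be $D$-close to $\mathcal{T}$, and suppose that it preserves $n$ and vanishes for $n>\Lambda$. Let $B,B'$ be self-adjoint contractions with $\|B'T-TB\|_1\leq D$ for all $T\in\mathcal{T}$.

\emph{(a)} One has $\|\dG(B')W-W\dG(B)\|\leq CD$. The matrix elements of $W$ between spectral subspaces of $\dG(B)$ and $\dG(B')$ for two intervals at distance at least $CD$ are $O(\Lambda^{-20})$.

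\emph{(b)} Let $B,B'$ be projections. Up to $O(\Lambda^{-20})$, $W$ is a superposition of total weight at most $e^{CD}$ of graded tensor products of two contractions of definite parity. These act from $F(B\kk)$ to $F(B'\kk')$ and between the complementary factors.

\emph{(c)} Let $B,B'$ be projections, and let $\Phi$ and $\Phi'\in\HH_{[-\Lambda,\Lambda]}^{\otimes N}$ be unit vectors with $\|W\Phi-\Phi'\|\leq\zeta$. Then
\begin{equation*}
S(\Phi';B')\leq S(\Phi;B)+CD+C_N\bigl(1+\zeta\Lambda+\langle\Phi',n1_{n>\Lambda}\Phi'\rangle\bigr).
\end{equation*}
Here $S(\Phi;B)$ may be replaced by the entropy of any density matrix within trace distance $\zeta$ of the reduced one.
\end{proposition}
\begin{proof}
(a) We have $e^{\pm B'}(T+X)e^{\mp B}=T+X_\pm$ with $\|X_\pm\|_*\leq CD$. So $e^{s\dG(B')}\widetilde We^{-s\dG(B)}$ has norm at most $e^{CD}$ for $\mathrm{Re}\,s=\pm1$. This gives the second claim. For $\mathrm{Re}\,s=0$ the norm is at most $2$. By the three lines theorem it is bounded for $|\mathrm{Re}\,s|\leq1/D$, and Cauchy's estimate at $s=0$ gives the first claim.

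(b) Replace $T$ by the contraction $B'TB+(1-B')T(1-B)$ and absorb the difference in $X$. In \eqref{exp}, split each $f_j$ and $g_j$ into its two components. The total weight of the resulting terms is at most $\det(1+4|X|)\leq e^{CD}$.

(c) Truncate $\Phi$ to Schmidt rank $e^s$. By (b), its image under $\widetilde W$ is the mean of a random vector of norm at most $e^{CD}$ and Schmidt rank at most $e^s$. Some average of $e^{2CD}\Lambda^{40}$ samples is within $\Lambda^{-20}$ of this mean (Maurey's empirical method). Hence $\tau'(s+CD)\leq\tau(s)+C\zeta+O(\Lambda^{-20})$. Integrate up to $C_N\Lambda$ and use \eqref{L} and \eqref{tail}. The last claim holds because $\tau(s)$ is Lipschitz in the trace norm.
\end{proof}

\subsection{}
Let $P$ be the projection onto the Hardy space $H^2\subset\hh$, and let $\|f\|_a:=\sum_k|\hat f_k|q^{-|k|/4}$. For a real function $y$ put $P[y]:=e^{i\varphi}Pe^{-i\varphi}$, where $\varphi'$ is $y$ minus the fractional part of its mean. Then
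\begin{equation}\label{hankel}
\|P[y]-P[\tilde y]\|_1\leq Cr,\qquad r:=1+\|y-\tilde y\|_a .
\end{equation}
Indeed, the Fourier coefficients of $e^{i(\varphi-\tilde\varphi)}$ are at most $e^{Cr-c|m|}$. Its commutator with $P$ has norm at most $2$, and is therefore within $O(1)$ in trace norm of a bounded operator of rank $O(r)$.

We need a Gaussian bound with a good constant for the operators
\begin{equation*}
P_+:=\sum_{m\geq0}(1-q^{m+1})|z^m\rangle\langle z^m|,\qquad
P_-:=\sum_{m\geq0}(1-q^{m+1})|z^{-m-2}\rangle\langle z^{-m-2}| .
\end{equation*}

\begin{proposition}[Gaussian bound]\label{gauss:prp}
There is a bounded sequence $c_k>0$ with $\sup_kc_kq^k<2$ such that, for real analytic $V$ of mean zero,
\[
\|\Gamma(e^VP_\pm e^{-V})\|\leq C\exp\Bigl(\sum_{k\geq1}c_k\,k|\hat V_k|^2\Bigr).
\]
\end{proposition}
\begin{proof}
By reflection it suffices to treat $P_+$. The nonzero singular values of the idempotent $e^VPe^{-V}$ are at least one. The Szeg\H{o}-Widom formula \cite[Ch.~6]{S2} thus gives
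\[
\|\Gamma(e^VPe^{-V})\|^2=\det\nolimits_{H^2}(Pe^{2V}Pe^{-2V}P)=\exp\Bigl(4\sum k|\hat V_k|^2\Bigr).
\]
Write $(D_xf)(z):=f(xz)$, so that $P_+=(1-qD_q)P$. It remains to treat $e^V(1-qD_q)e^{-V}$ on $e^VH^2$. Replacing $e^V$ by the outer function of the same modulus shows that it is unitarily equivalent to $1-qe^GD_q$ on $H^2$, where $G:=2\sum_{k\geq1}(1-q^k)\hat V_kz^k$. For $q<x<1$,
\[
\|\Gamma(1-qe^GD_q)\|\leq\sum_r\|\wedge^r(e^GD_q)\|_1\leq\sum_r\|\wedge^r(e^GD_x)\|_2\,\|\wedge^rD_{q/x}\|_2 ,
\]
and $\sum_r\|\wedge^rD_{q/x}\|_2<\infty$. By Cauchy's determinant,
\[
\|\wedge^r(e^GD_x)\|_2^2=x^{r(r-1)}\,\mathbb{E}\exp\sum_{k\geq1}\Bigl(2\mathrm{Re}(\hat G_kt_k)+\frac{x^{2k}}k|t_k|^2\Bigr),
\]
where $t_k$ is the trace of the $k$th power of a Haar distributed matrix in $U(r)$. Szeg\H{o}'s inequality \cite[Ch.~6]{S2} states that $\mathbb{E}\exp\sum2\mathrm{Re}(f_kt_k)\leq\exp\sum k|f_k|^2$. We linearize the terms $|t_k|^2$ by Gaussian integrals and apply it. This bounds the last display by $C_x\exp\sum k|\hat G_k|^2/(1-x^{2k})$. So we may take $c_k=2+2(1-q^k)^2/(1-x^{2k})$. As $x\downarrow q$, $c_kq^k$ tends uniformly to $4q^k/(1+q^k)\leq4q/(1+q)<2$.
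\end{proof}

\subsection{}
Fix a site $x$. Let $U:F(\hh\oplus\hh)=F(\hh)\otimes F(\hh)\to F(\hh)$ be the partial isometry that identifies $\HH_{[x,\infty)}\otimes\HH_{(-\infty,x)}$ with $\HH_{\mathbb{Z}}$ and vanishes on the orthogonal complement. Let $\mu_\pm$ and $n_\pm$ refer to these two factors. Take measures $\kappa_\pm$, a number $R$ with $\log^4\Lambda\leq R\leq\Lambda^2$, and $k_0:=\lceil24\log\Lambda/|\log q|\rceil$. We define the cutoff
\begin{equation*}
\chi:=1_{\{n\leq\Lambda,\ |n_--\kappa_-(\T)|\leq R\}}\prod_{k=1}^{k_0}\frac1{\pi^2}\int_{o\in\mathbb{C}^2,\,|o|\leq2R}
e^{-\sum_\pm|(\mu_\pm-\kappa_\pm)_k-o_\pm|^2}\,do .
\end{equation*}
Then $0\leq\chi\leq1$. Up to $O(\Lambda^{-20})$, $\chi$ equals one where $n\leq\Lambda$ and $|\mu_\pm-\kappa_\pm|\leq R$. Up to the same error, it vanishes unless $|(\mu_--\kappa_-)_k|\leq3R$ for $0\leq k\leq k_0$.

\begin{proposition}[One cut]\label{cut:prp}
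The operator $U\chi$ is $C\log^4\Lambda$-close to the family
\[
T(f_+,f_-)=P[y]v_+f_++(1-P[y])v_-f_- .
\]
Here $v_\pm$ are functions with $|v_\pm|\leq1$, and $v_+=e^{i\varphi+g}$ with $\varphi$ real and $\|g\|_a\leq1$. Moreover,
\begin{equation*}
\|y-x-K*\kappa_-+\theta'*(\kappa_++\kappa_-)\|_a\leq CR,\qquad
\|\varphi'-(K-\theta')*\kappa_-\|_a\leq CR .
\end{equation*}
\end{proposition}
\begin{proof}
Translation by one site is $\Gamma(z)$, so we take $x=0$. We first fix $n_\pm$.

\emph{The kernel.} Put $\{a,c\}:=\mathrm{Im}\sum_{k\geq1}a_k\bar c_k=\int\theta*c\,da$. By \eqref{bethe}, juxtaposition is multiplication by $\Gamma(z^{n_-}\oplus1)e^{i\{\mu_+,\mu_-\}}$ followed by the wedge product. The wedge product is the second quantization of $(f_+,f_-)\mapsto f_++f_-$.

The projections onto the half-lines are given by the refined Cauchy identity of Kirillov-Noumi and Warnaar \cite[Thm.~2]{BW}. For Hall-Littlewood polynomials in $n$ variables, and with $\Delta$ the Vandermonde product, it reads
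\[
\sum_{\lambda_n\geq0}\prod_{l\geq0}(q;q)_{m_l}P_\lambda(x)P_\lambda(y)
=\frac{\prod_{i,j}(1-qx_iy_j)}{\Delta(x)\Delta(y)}\det\Bigl[\sum_{m\geq0}(1-q^{m+1})(x_iy_j)^m\Bigr].
\]
The right-hand side of \eqref{bethe} equals
\[
\prod_l(q;q)_{m_l}^{1/2}\,P_\lambda(z)\Delta(z)\exp\Bigl(\tfrac12\sum_{k\geq1}|\mu_k|^2\Bigr).
\]
Hence the distribution kernel of the projection onto $\HH_{[0,\infty)}$ is that of $\Gamma(P_+)$ times
$\exp(\frac12\sum_{k\geq1}|a_k-a_k'|^2-i\{a,a'\})$. Here $a$ and $a'$ are the outgoing and incoming values of $\mu_+$. The reflection $l\mapsto-1-l$ acts on \eqref{bethe} by complex conjugation followed by $\pm\Gamma(z^{n-2})$. This gives the projection onto $\HH_{(-\infty,0)}$, with variables $c,c'$.

Put $d:=a-a'$ and $e:=c-c'$. It follows that $U$ is the wedge product applied to the operator whose kernel is that of $\Gamma(z^{n_-}P_+\oplus z^{n_-}P_-z^{-n_-})$ times
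\begin{equation}\label{mult}
\exp\Bigl(\tfrac12\sum_{k\geq1}(|d_k|^2+|e_k|^2)+i\{a,c\}-i\{a,a'\}+i\{c,c'\}\Bigr).
\end{equation}

\emph{Linearization.} We write \eqref{mult} as an average of exponentials of linear functionals, in the spirit of the dual fields of \cite{KBI}. Fix the integration variables $o$ in $\chi$, which range over a volume $e^{O(\log^2\Lambda)}$. Absorb them in signed measures $\tilde\kappa_\pm$. These satisfy $\|\theta'*(\tilde\kappa_\pm-\kappa_\pm)\|_a\leq CR$. With $\alpha:=a'-\tilde\kappa_+$ and $\gamma:=c'-\tilde\kappa_-$, the phase in \eqref{mult} is a constant plus
\begin{align*}
&\{\alpha,\tilde\kappa_-\}-\{\gamma,\tilde\kappa_+\}+\{d+e,\tilde\kappa_--\tilde\kappa_+\}\\
&\qquad+\{\alpha,\gamma\}+\{d+e,\gamma-\alpha\}+\{d,e\}.
\end{align*}
The first line is already linear. The rest of \eqref{mult}, together with the Gaussians from $\chi$, is a product over $k\geq1$ of exponentials of quadratic forms in $(d_k,e_k,\alpha_k,\gamma_k)\in\mathbb{R}^8$.

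Fix $s>\frac12$ with $s\sup_kc_kq^k<1$. For $k\leq k_0$, the $k$th factor is $\exp(s|d_k|^2+s|e_k|^2)$ times a fixed, decaying, complex Gaussian. We write the former as a Gaussian average of real exponentials. We write the latter by Fourier inversion; the modulus of its Fourier transform is a constant times a centered Gaussian density. For $k>k_0$ we use that every complex symmetric matrix has the form $AA^{\mathsf T}$. The $k$th factor is then a Gaussian average of complex exponentials.

Let $\zeta_k$ be the standard Gaussian vector used for the $k$th factor, and put $\Xi:=\sum_kq^{k/8}|\zeta_k|$. This variable has Gaussian tails. The random linear functional obtained is the sum of the integrals of functions $V_+,V_-,G_+,G_-$ against $d,e,\alpha,\gamma$ respectively. These functions have mean zero and the following properties.
\begin{itemize}
\item They and their derivatives have norm $\|\cdot\|_a\leq C\Xi$.
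\item $\|\mathrm{Re}\,G_\pm\|_a\leq C\Lambda^{-3}\Xi$, since only the $k>k_0$ contribute.
\item The $k$th Fourier coefficients of $\mathrm{Re}\,V_\pm$ are independent circular Gaussians of variance $sq^k/k$ for $k\leq k_0$. For $k>k_0$ their variance is $O(q^k/k)$.
\end{itemize}
For $k>k_0$ we use $a'_k,c'_k$ themselves as variables if $|\kappa_\pm|>\Lambda^3$; this case does not occur below, and we disregard it. Passing from $\alpha,\gamma$ to $a',c'$ then costs a scalar factor of modulus at most $e^{C\Lambda^{-1}\Xi}$, as all our $\kappa_\pm$ have mass $O(\Lambda^2)$.

Multiplication of the kernel by such an exponential just multiplies the one-particle operators by functions on the left and right. So $U\chi$ is, on the given sector, a superposition of weight $e^{O(\log^2\Lambda)}$ of Gaussian averages of the operators $\Gamma(M)$, with the scalar factors just described, where
\begin{equation*}
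M(f_+,f_-):=\sum_\pm u\,e^{V_\pm}P_\pm e^{-V_\pm}\,\bar u\,v_\pm f_\pm,
\end{equation*}
\[
u:=z^{n_-}e^{i\theta*(\tilde\kappa_--\tilde\kappa_+)},\qquad v_+:=z^{n_-}e^{i\theta*\tilde\kappa_-+G_+},\qquad v_-:=e^{-i\theta*\tilde\kappa_++G_-}.
\]
The averages of the multipliers converge in $C^\infty$, so they may be applied to the distribution kernels.

\emph{Truncation.} The ranges of $e^{V_\pm}P_\pm e^{-V_\pm}$ lie in $e^{V_+}H^2$ and $e^{V_-}(H^2)^\perp$. The orthogonal projections onto these spaces are $P[y_+]$ and $1-P[y_-]$, with $\|y_\pm\|_a\leq C\Xi$. By \eqref{hankel}, the row formed by them differs from the contraction $(P,1-P)$ by $C(1+\Xi)$ in trace norm. On at most $\Lambda$ particles we thus have
\[
\|\Gamma(M)\|\leq e^{C(1+\Xi)}\prod_\pm\|\Gamma(e^{\mathrm{Re}V_\pm}P_\pm e^{-\mathrm{Re}V_\pm})\| .
\]
By Proposition \ref{gauss:prp} and the choice of $s$, this has a moment of some order greater than one that is bounded uniformly in $\Lambda$. By H\"older's inequality, discarding the event $\Xi>\log^2\Lambda$ costs at most $\exp(C\log^2\Lambda-c\log^4\Lambda)$ in norm.

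On the remaining event, $e^{V_+}P_+e^{-V_+}-P$ and $e^{V_-}P_-e^{-V_-}-(1-P)$ have singular values at most $\exp(C\log^2\Lambda-cj)$. Hence $M=T+X$ with $\|X\|_*\leq C\log^4\Lambda$ and $y=n_-+\theta'*(\tilde\kappa_--\tilde\kappa_+)$. We multiply $v_\pm$ by $e^{-1/\Lambda}$ to get $|v_\pm|\leq1$; this costs a factor $e^{n/\Lambda}\leq e$ in the weight. The projection onto the sector $(n_+,n_-)$ is an average over constant phases in $v_\pm$. Summing over the $O(\Lambda^2)$ sectors completes the proof.
\end{proof}

As indicated in the proof, Proposition \ref{cut:prp} is asserted and used only for reference measures of mass $O(\Lambda^2)$.

Now let $x_1<\dots<x_N$ divide $\mathbb{Z}$ into $I_0<\dots<I_N$, and take reference measures $\kappa_0,\dots,\kappa_N$ with sum $\kappa$. Put
\begin{subequations}\label{many}
\begin{align}
y_j&:=x_j+K*(\kappa_0+\dots+\kappa_{j-1})-\theta'*\kappa,\\
E_j&:=P[y_1]\cdots P[y_j](1-P[y_{j+1}]),
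\end{align}
where the last factor is omitted for $j=N$. Let $W:F(\hh^{N+1})\to F(\hh)$ be the product of the maps $U\chi$ that join $I_{j-1}$ to $I_j\cup\dots\cup I_N$. Then $W$ is $C_NR$-close to the contractions
\begin{equation}
T(f_0,\dots,f_N)=\sum_jE_jv_jf_j,\qquad|v_j|\leq1 .
\end{equation}
\end{subequations}
This follows by induction from \eqref{hankel}, because $v_+P[y]=P[y+\varphi']v_++O(1)$ in trace norm.

Let $\Phi\in\bigotimes_j\HH_{I_j}$ be a unit vector with juxtaposition $\Psi$. By telescoping,
\begin{equation}\label{approx}
\|W\Phi-\Psi\|\leq C_N(\Lambda^{-20}+\mathsf{p}^{1/2}).
\end{equation}
Here $\mathsf{p}$ bounds the probability that $n>\Lambda$. It also bounds, for each interval $I_{j-1}$ or $I_j\cup\dots\cup I_N$, the probability that its measure $\mu$ is farther than $R$ from its reference value.

\section{Entropy of narrow bands}\label{sec5}
Let $\omega$ be clustering, and let $\ell$ run through the period times the powers of two. Let $\Psi\in F(\hh)$ represent $\omega_{[0,\ell)}$, and write $\langle\cdot\rangle$ for expectations in $\Psi$. For $J\subset\T$ put $S_\ell(J):=S(\Psi;1_J)$. We take $\Lambda=\ell^2$ and
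\begin{equation*}
\eta:=\ell^{-1}\log^5\ell,\qquad J_u:=\{\xi\mid u\leq v(\xi)<u+\eta\}.
\end{equation*}
The number of arcs in $J_u$ is bounded, since $v$ is analytic and nonconstant.

\begin{proposition}[Narrow bands]\label{band:prp}
For $L=2^j\ell$ with $j\geq0$,
\begin{equation}\label{super}
S_L(J_u)/L\geq\bigl(S_\ell(J_u)-C\log^4\ell\bigr)/\ell .
\end{equation}
Moreover, there is a null set $\mathcal{N}$, independent of $\varepsilon$, such that \eqref{nr} implies
\begin{equation}\label{narrow}
\liminf_{\ell\to\infty}\frac1{\eta\ell}\int_{\mathbb{R}}S_\ell(J_u)\,du\geq\sy(\rho).
\end{equation}
\end{proposition}

The proof occupies Subsections \ref{double}--\ref{stein}.

\subsection{}\label{double}
Cut $[0,2\ell)$ at $\ell$, with $\kappa_\pm=0$ and $R=\Lambda^2$. By (i), \eqref{pauli} and \eqref{approx}, the contraction $(\Gamma(Z)U\chi)^*$ maps the vector representing $\omega_{[0,2\ell)}$ to its two-block form, up to $O(\Lambda^{-10})$. For $T$ as in Proposition \ref{cut:prp} and $J=J_u$ we have
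\[
\|1_JZT-ZT(1_J\oplus1_J)\|_1\leq\|[1_J,Z]\|_1+2\|Z[1_J,P[y]]\|_1\leq C\log\Lambda .
\]
To see the last bound, note that $\|y\|_a\leq C\Lambda^2$. Up to contractions and negligible errors, both terms are therefore sums of boundedly many matrices $(i+j+1)^{-1}$ with $0\leq i\leq C\Lambda^2$ and $j\geq0$. These have trace norm $O(\log\Lambda)$, as one sees from $(i+j+1)^{-1}=\int_0^1s^is^jds$.

By (iii), the mutual information of the two blocks is bounded. Proposition \ref{transfer:prp}(c) thus gives $2S_\ell(J)\leq S_{2\ell}(J)+C\log^4\ell$, where $C$ depends on $J$ only through its number of arcs. Iteration proves \eqref{super}.

\subsection{}\label{mono}
For the rest of the proof we put
\[
R:=\ell^{0.62},\qquad b:=\lfloor\ell^{0.64}\rfloor,\qquad b_1:=b\lfloor\ell^{0.34}\rfloor,
\]
and we write $\prec$ for inequalities up to powers of $\log\ell$.

Define a new angle $k(\xi)$ by $k'=w/(1+\nu)$. The functions
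\[
e_m:=(k')^{1/2}\exp(imk-i\ell\,\theta*\rho),\qquad m\in\mathbb{Z},
\]
form an orthonormal basis of $\hh$. We identify $e_m$ with $e^{imk}$ and use $k$ as the variable. The Hardy projections in the angles $k$ and $\xi$, acting on half-densities, differ by an operator with smooth kernel. For $x=\lfloor y/(1+\nu)\rfloor$, the projection onto the $e_m$ with $m\geq y$ is therefore within $O(1)$ in trace norm of $P[xw-\ell\theta'*\rho]$. The latter is the projection in \eqref{many} for a cut at $x$, when each piece $I$ of $[0,\ell)$ has the reference measure $|I|\rho$.

Consider an interval of indices $m$ inside $[0,(1+\nu)\ell]$, with projection $p$. Cutting at the two corresponding sites gives a three-block vector $\Phi$ and a map $W$. This map is $CR$-close to contractions $T$ satisfying
\begin{equation}\label{three}
\|pT-T(0\oplus1\oplus0)\|_1\leq C,\qquad\|E_1-p\|_1\leq C,\qquad\|W\Phi-\Psi\|\leq C\ell^{-0.12}.
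\end{equation}
The last bound comes from Proposition \ref{apriori:prp} and \eqref{approx}.

Let $\mathcal{Y}$ be the largest initial interval of integers in $[0,(1+\nu)\ell-b_1)$ that is a union of consecutive \emph{segments} of length $b_1$. For $y\in\mathcal{Y}$, let $p_y$ project onto $e_y,\dots,e_{y+b-1}$, and let $\Psi_y:=W\Phi$ be the corresponding vector in \eqref{three}.

Let $f_j\in p_y\hh$ be unit vectors. Let $Y_j$ be mutually anticommuting odd self-adjoint unitaries, acting on the modes outside $p_y$ and possibly on additional modes in the tracial state. We claim that for every vector $\Omega$,
\begin{equation}\label{monogamy}
\sum_j|\langle\Omega,\psi^\#(f_j)Y_j\Psi_y\rangle|^2\leq CR\,\|\Omega\|^2 .
\end{equation}

Put $\gamma(f):=\psi(f)+\psi^*(f)$. By duality, it suffices to show that $\|X\Psi_y\|^2\leq CR$ for $X=\sum_ji\gamma(f_j)Y_j$ with $f_j\in p_y\hh$ and $\sum\|f_j\|^2=1$. A real singular value decomposition gives $X=\sum_jt_j\,i\gamma_jY'_j$. Here $\sum t_j^2=1$, there are at most $2b$ terms, and the $\gamma_j$ (inside) and $Y_j'$ (outside) are anticommuting self-adjoint unitaries.

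Let $\sigma$ be a product of even states inside and outside. In the expansion of $e^{sX}=\prod_j(\cosh st_j+i\gamma_jY_j'\sinh st_j)$, only monomials of even degree $r$ in the $Y'_j$ contribute to $\sigma(e^{sX})$. Reversing the order of the $Y'_j$ multiplies such a monomial by $i^r$, and it maps states to states. So $\sigma(e^{sX})$ is the expectation of $\prod_j(\cosh st_j+i\cdot i\gamma_jY'_j\sinh st_j)$ in another state. Hence
\[
\sigma(e^{sX})\leq\prod_j(\cosh2st_j)^{1/2}\leq e^{s^2}.
\]
(This is the fermionic partial transpose \cite{SSR}; a closely related estimate appears in \cite{LB}.) Combining this with (iii) and Proposition \ref{transfer:prp}(b) gives
\[
\|1_{|X|>s}\Psi_y\|\leq e^{CR-s^2/8}+O(\Lambda^{-20}).
\]
Since $\|X\|^2\leq2b$, the claim follows.

\subsection{}\label{errors}
Introduce the unit wave packets $g_{y,k}:=b^{-1/2}\sum_{m=y}^{y+b-1}e^{-imk}e_m$. Let $\nn_\ell$ be the $b$th Fej\'er mean of $\nn$ in the angle $k$, so that $\nn_\ell\to\nn$ almost everywhere. Let $\mathcal{E}_y$ be the normalized partial trace over the modes in $p_y$, and let $\mathcal{A}(J)$ be the algebra generated by the $\psi^\#(f)$ with $f\in L^2(J)$. With $\Sigma$ running over the segments and $\av$ denoting an average, we define
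\begin{align*}
\mathsf{e}_1(u)&:=\av_{y\in\mathcal{Y}}\,\sup_{f,Y}|\langle\psi^*(f)\mathcal{E}_yY\rangle|,\\
\mathsf{e}_2(k)&:=\av_\Sigma\bigl\|\bigl(\av_{y\in\Sigma}\psi^*(g_{y,k})\psi(g_{y,k})-\nn_\ell(k)\bigr)\Psi\bigr\|,\\
\mathsf{e}_3(k,\tilde k)&:=\av_\Sigma\max_{\#,\#}\bigl\|\av_{y\in\Sigma}\psi^\#(g_{y,k})\psi^\#(g_{y,\tilde k})\Psi\bigr\| .
\end{align*}
The supremum is over unit vectors $f\in p_y\hh$ and odd contractions $Y\in\mathcal{A}(J_u)$. We show that
\begin{equation}\label{eee}
\int\mathsf{e}_1\prec\ell^{-0.19},\qquad\int\mathsf{e}_2\prec\ell^{-0.02},\qquad\iint\mathsf{e}_3\prec\ell^{-0.005}.
\end{equation}

\emph{First bound.} Up to a factor two, we may take $Y$ to be an odd self-adjoint unitary, by convexity. For $u\in u_0+\eta\mathbb{Z}$ the $O(1/\eta)$ nonempty bands $J_u$ are disjoint, so any such $Y_u\in\mathcal{A}(J_u)$ anticommute. In each $Y_u$, replace the modes in $p_y$ by one common auxiliary copy in the tracial state. The resulting operators $\tilde Y_u$ still anticommute, and $\langle\psi^*(f_u)\mathcal{E}_yY_u\rangle=\langle X_u\rangle$ with $X_u:=\psi^*(f_u)\tilde Y_u$. With $\Omega:=\Psi-\Psi_y$,
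\[
|\langle X_u\rangle|\leq|\langle\Psi,X_u\Psi_y\rangle|+|\langle\Omega,X_u^*\Psi_y\rangle|+\|\Omega\|^2 .
\]
Sum over $u$ using \eqref{monogamy}, and integrate over $u_0\in[0,\eta)$. This gives $\int\mathsf{e}_1\leq C(\eta R)^{1/2}+C\ell^{-0.24}$.

\emph{Second bound.} Let $p,W,\Phi$ belong to the segment $\Sigma$ as in \eqref{three}. We have
\[
\av_{y\in\Sigma}|g_{y,k}\rangle\langle g_{y,k}|=b_1^{-1}\sum_{|j|<b}(1-|j|/b)e^{-ijk}A_j .
\]
Here $A_j$ is a weighted shift of norm at most one, within $O(b)$ in trace norm of $pe^{ijk(\cdot)}$. Let $Q_1$ denote the charges of the middle block. Proposition \ref{transfer:prp}(a), applied to real and imaginary parts, gives $\|\dG(A_j)W-WQ_1(e^{ijk(\cdot)})\|\leq Cb$.

By Parseval's identity we may therefore replace the average in $\mathsf{e}_2$ by $Q_1(F_k)/b_1$ acting on $\Phi$, where $F_k$ is the Fej\'er kernel centered at $k$. The error in $L^2(dk)$ is $O(b^{3/2}/b_1+\ell^{-0.12})$. As a function of $\xi$, $F_k$ is exponentially close to a trigonometric polynomial of degree $O(b)$, and it is bounded in $L^1$. The middle block has length $b_1/(1+\nu)+O(1)$. So \eqref{var} gives $\|(Q_1(F_k)/b_1-\nn_\ell(k))\Phi\|\leq C(b/b_1)^{1/2}$.

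\emph{Third bound.} Expand the squared norm as an average over $y,y'\in\Sigma$. The pairs with $|y-y'|<b$ contribute $O(b/b_1)$. For the other pairs, move the two operators with label $\tilde k$ to the left. The anticommutator that arises has integral $\prec1/b$ in $k$. What remains has the form $\langle\Omega,\psi^\#(g_{y,k})\psi^\#(g_{y',k})\Psi\rangle$, where $\|\Omega\|\leq1$ and $\Omega$ is independent of $k$. For $k$ in a coset of $2\pi\mathbb{Z}/b$ the $g_{y',k}$ are orthonormal. By \eqref{monogamy}, the mean modulus over $k$ is thus $O((R/b)^{1/2}+\ell^{-0.12})$. This proves \eqref{eee}.

Since $\ell$ grows geometrically, the Borel-Cantelli lemma shows that almost everywhere, for all large $\ell$,
\begin{equation}\label{good}
\mathsf{e}_1(u)\leq\ell^{-0.185},\qquad\mathsf{e}_2(k)\leq\ell^{-0.001},\qquad\mathsf{e}_3(k,\tilde k)\leq\ell^{-0.001}.
\end{equation}
We define $\mathcal{N}$ as the exceptional set for the third inequality. It does not involve $\varepsilon$.

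\subsection{}\label{stein}
We now prove \eqref{narrow} by a fermionic version of Stein's method \cite{St}. Assume \eqref{nr}. Then almost every $u$ is a regular value of $v$, with preimages $k_1,\dots,k_r$, such that \eqref{good} holds for $u$, for all $k_a$ and for all pairs of distinct $k_a$, and such that $\nn_\ell(k_a)\to\nn(k_a)$. Fix such a $u$. For large $\ell$, $J:=J_u$ consists of $r$ arcs $J^a\ni k_a$, of Haar measure
\[
|J^a|=(1+o(1))\frac{\eta\,w}{2\pi(1+\nu)|v'|}\Big|_{k_a},
\]
where $v'$ is the derivative in $\xi$. The functions
\begin{equation}\label{modes}
f=|J^a|^{-1/2}1_{J^a}e^{ijk/|J^a|},\qquad\log\ell\leq j\leq(1+\nu)\ell|J^a|-\log\ell,
\end{equation}
are orthonormal. Since $|\langle e_m,f\rangle|^2\leq C|J^a|^{-1}(m-j/|J^a|)^{-2}$, they satisfy
\begin{equation}\label{window}
f=b^{-1}\sum_{y\in\mathcal{Y}}p_yf+o(1).
\end{equation}

Take one such $f$, say with $a=1$, and write $\nn_1:=\nn_\ell(k_1)$. For an odd contraction $Y\in\mathcal{A}(J)$, consider the bounded linear functional
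\[
\mathcal{K}(g):=(1-\nn_1)\langle\psi^*(g)Y\rangle-\nn_1\langle Y\psi^*(g)\rangle .
\]
We claim that $\mathcal{K}(f)=o(1)$, uniformly in $f$ and $Y$.

Put $\delta:=(b\eta)^{1/2}$ and $h_{y,a}:=b^{1/2}1_{J^a}e^{iy(k-k_a)}$. Taylor expansion of $e^{i(m-y)(k-k_a)}$ gives
\begin{equation}\label{rank}
\Bigl\|p_y1_J-\sum_a|g_{y,k_a}\rangle\langle h_{y,a}|\Bigr\|_1\leq C\delta^3,\qquad\|h_{y,a}\|\leq C\delta .
\end{equation}
Within a segment, $h_{y,a}$ varies by $O(\delta\eta b_1)$ in norm.

Choose a real orthonormal basis $f_i$ of $p_y\hh$ consisting of eigenvectors of $p_y1_Jp_y$. Then $\sum_i\|1_Jf_i\|\leq C\delta$. Let $\partial_i$ be half the graded commutator with $\gamma(f_i)$. It maps $\mathcal{A}(J)$ into itself with norm at most $\|1_Jf_i\|$. The maps $\gamma(f_i)\partial_i$ are commuting projections, and $\mathcal{E}_y=\prod_i(1-\gamma(f_i)\partial_i)$. Hence
\[
Y=\mathcal{E}_yY+\sum_i\gamma(f_i)\partial_iY+O(\delta^2).
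\]
Abbreviate $\psi_a:=\psi(g_{y,k_a})$. By \eqref{rank}, this becomes
\[
Y=\mathcal{E}_yY+\sum_a(\psi_aY_{y,a}+\psi_a^*Y_{y,a}')+O(\delta^2),
\]
where $Y_{y,a}$ and $Y'_{y,a}$ are the anticommutators of $Y$ with $\psi^*(h_{y,a})$ and $\psi(h_{y,a})$. They are even elements of $\mathcal{A}(J)$ of norm $O(\delta)$, so they commute with $\psi_1^*$ up to $O(\delta^2)$. Also $(\psi_1^*)^2=0$, and $\langle g_{y,k_a},g_{y,k_1}\rangle=O(1/b)$ for $a\neq1$. It follows that
\begin{align*}
\mathcal{K}(g_{y,k_1})={}&\langle\psi_1^*\mathcal{E}_yY\rangle+\langle(\psi_1^*\psi_1-\nn_1)Y_{y,1}\rangle\\
&+\sum_{a\neq1}\langle\psi_1^*\psi_aY_{y,a}+\psi_1^*\psi_a^*Y'_{y,a}\rangle+O(\delta^2).
\end{align*}
Insert $p_yf=\langle h_{y,1},f\rangle g_{y,k_1}+O(\delta^3)$ in \eqref{window}. In the terms with $Y_{y,a}$ or $Y'_{y,a}$, freeze the $h_{y,a}$ on each segment. This gives
\[
|\mathcal{K}(f)|\leq o(1)+C\frac{\ell\delta}b\,\mathsf{e}_1(u)
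+C\frac{\ell\delta^2}b\Bigl(\mathsf{e}_2(k_1)+\sum_{a\neq1}\mathsf{e}_3(k_a,k_1)+\eta b_1+\delta\Bigr).
\]
Since $\ell\delta/b\prec\ell^{0.18}$ and $\ell\delta^2/b=\log^5\ell$, the claim follows from \eqref{good}.

Let $Y'$ be a contraction acting on the modes of $L^2(J)$ orthogonal to $f$. Apply the claim to $Y=Y'$ if $Y'$ is odd, and to $Y=\psi(f)Y'$ if $Y'$ is even. This gives $\langle\psi^*(f)Y'\rangle=o(1)$ and $\langle(\psi^*(f)\psi(f)-\nn_1)Y'\rangle=o(1)$, respectively. For the opposite parities these expectations vanish, because the state is even.

On $\mathcal{A}(J)$ the state is therefore within $o(1)$, in trace norm, of the product of a mode $f$ with occupation $\nn(k_1)$ and the state of the other modes. The conditional entropy of a two-level system is uniformly continuous, whatever the dimension of the conditioning system \cite[Lem.~2]{W}. Removing the modes \eqref{modes} one at a time, we conclude that
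\[
\liminf_{\ell\to\infty}\frac{S_\ell(J_u)}{\eta\ell}\geq\sum_{v(\xi)=u}\frac{w(\xi)h(\nn(\xi))}{2\pi|v'(\xi)|}.
\]
Fatou's lemma gives \eqref{narrow}, and Proposition \ref{band:prp} is proven.

\subsection{}\label{upper}
We turn to Proposition \ref{yy:prp}, first for a clustering state. The bound on $\mathsf{e}_2$ shows that $\nn\leq1$. The $g_{y,k}$ with $y\in\mathcal{Y}$ in a coset of $b\mathbb{Z}$ and $k$ in a coset of $2\pi\mathbb{Z}/b$ are orthonormal. If $p$ projects onto their span, then
\[
S(\omega_{[0,\ell)})\leq\sum_{y,k}h\bigl(\langle\psi^*(g_{y,k})\psi(g_{y,k})\rangle\bigr)+S(\Psi;1-p).
\]
Average over the two cosets. By concavity and the bound on $\mathsf{e}_2$, the sum is on average at most $\ell\sy(\rho)+o(\ell)$. For the same reason $\langle\dG(1-p)\rangle$ is on average $o(\ell)$. Choose cosets for which both bounds hold.

Now apply \eqref{pauli} with $\Lambda=(1+\nu)\ell$. Up to $o(1)$, the reduced state on $1-p$ has $o(\ell)$ particles in $O(\ell)$ modes, so it lives in dimension $e^{o(\ell)}$. By \eqref{L} and \eqref{tail}, $S(\Psi;1-p)=o(\ell)$. Hence $s(\omega)\leq\sy(\rho)$.

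For an arbitrary state $\sigma$, condition $\sigma_{[0,L)}$ on $n\leq m$ and repeat it independently on all blocks of length $L$. The resulting states are clustering. As $m\to\infty$ and then $L\to\infty$, their root densities converge weakly to that of $\sigma$, and the lower limit of their mean entropies is at least $s(\sigma)$. The inequality $\rho\leq w$ is weakly closed. The functional
\[
\sy(\rho)=\inf_{g\in C(\T)}\int\bigl(g\rho+w\log(1+e^{-g})\bigr)
\]
is weakly upper semicontinuous. This proves Proposition \ref{yy:prp}.

\section{Proof of the main Theorem \ref{main:thm}}\label{sec6}
Fix $\ell$ and $\eta\leq1$ as in Section \ref{sec5}. The first three steps show that
\begin{equation}\label{key}
\liminf_{t\to\infty}\frac{S(\omega^t_{[0,\eta t)})}{\eta t}\geq\frac1{\eta\ell}\int S_\ell(J_u)\,du-\frac C{\log\ell}.
\end{equation}

\subsection{}\label{step1}
Let $\Psi_0$ represent the restriction of $\omega$ to $[-a_t,a_t)$, where $a_t/t\to A$, and put $\Psi_t:=\Gamma(e^{-it\varepsilon})\Psi_0$. We take $A\geq A_0$, with $A_0>1+\|\varepsilon'\|_\infty$ a large constant. By the Lieb-Robinson bound, $\Psi_t$ and $\omega^t$ then agree on $[0,\eta t)$ up to $o(1)$ in trace norm. Put $\Lambda:=(2A\nu+2A)t$, so that $\langle n1_{n>\Lambda}\rangle=o(t)$.

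Divide $[-a_t,a_t)$ into a fixed number of blocks $I_i$ of length $(\delta+o(1))t$, flanked by two empty half-lines. Let $\Phi_0$ be the corresponding block form of $\Psi_0$. Let $W_0$ be the map of \eqref{many} with $R=t^{3/4}$ and reference measures $|I_i|\rho$ on the blocks, zero on the half-lines. By \eqref{approx}, $W_0\Phi_0=\Psi_0+o(1)$. A cut at the site $xt$ has the curve $t(xw+A\nu)+o(t)$. We therefore use coordinates $(x,\xi)$ on the phase space $\mathbb{R}\times\T$, defined by $y=xw(\xi)+A\nu$.

Let $W_1$ be another such map, with one or two cuts and $R=\delta t$. Its reference measures are $t$ times fixed measures with sum $2A\rho$. Let $E_j'$ be its operators \eqref{many}. Consider a cut at $\lfloor x_0t\rfloor$ with the measure $t\kappa$ on its left. Conjugation by $e^{it\varepsilon}$ adds $t\varepsilon'$ to its curve. In our coordinates the resulting curve is $x=X(\xi)$, where
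\begin{equation}\label{X}
Xw=x_0+\varepsilon'+K*(\kappa-A\rho).
\end{equation}
If $0\leq\kappa\leq2A\rho$ and $0\leq x_0\leq1$, then $|X|<A$.

For large $t$, the contraction
\[
W:=W_0^*\,\Gamma(Ze^{it\varepsilon})\,W_1
\]
is $C\delta t$-close to the block matrices $T$ with entries $\bar v_iE_i^*Ze^{it\varepsilon}E_j'v_j'$. We estimate these by the Weyl law. Consider a polynomial in $Z$, in projections $P[ty]$ and in piecewise continuous functions of $\xi$, each of whose monomials contains $Z$. Its squared Hilbert-Schmidt norm is $t\int|\text{symbol}|^2+o(t)$, where the symbol of $P[ty]$ is the indicator of the region above the curve $y$. (For smooth symbols this is the semiclassical calculus with $\hbar=1/t$ \cite{Z}. Smoothing the jumps costs an arbitrarily small multiple of $t$.)

The symbol of $E_i$ is the indicator of the $i$th block in the variable $x$. The symbol of $e^{it\varepsilon}E_j'e^{-it\varepsilon}$ is the indicator of the $j$th region bounded by the curves $X$. Let $B=\bigoplus B_j$ and $B'=\bigoplus B_i'$ consist of piecewise continuous functions with values in $[-1,1]$. Suppose that $B'_i(\xi)=B_j(\xi)$ whenever the two regions meet above $\xi$, with at most two exceptional blocks for each $\xi$. The functions $v_i,v_j'$ commute with $B'_i,B_j$, so $\|B'T-TB\|_2^2\leq C\delta t$. The rank of $B'T-TB$ is at most $Ct$. Hence
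\begin{equation}\label{D}
\text{Proposition \ref{transfer:prp} applies to }W,B,B'\text{ with }D=C\delta^{1/2}t,
\end{equation}
where $C$ is independent of $\delta$.

\subsection{}\label{step2}
Next we locate the cuts. Cut $\Psi_t$ at $\lfloor x_0t\rfloor$, with $x_0\in\{0,\eta\}$, and let $\Phi$ be its two-block form. We claim that, in probability,
\begin{equation}\label{lln}
\mu_-/t\to(A+x_0-v)\rho,\qquad(\mu_++\mu_-)/t\to2A\rho .
\end{equation}
By locality, each $Q(z^k)$ is additive across the cut up to a bounded operator. The second limit therefore follows from conservation and \eqref{var}.

For the first limit, let $\kappa$ lie in the support of a subsequential limit law of $\mu_-/t$. Then $0\leq\kappa\leq2A\rho$. Use $W_1=U\chi$ with the reference measure $t\kappa$ on the left. Along the subsequence,
\[
\langle\Phi_0,W\Phi\rangle=\langle\Phi,\chi\Phi\rangle+o(1)
\]
stays away from zero.

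Let $f$ be a real trigonometric polynomial with $|f|\leq1$. Take $B=f$ on the left factor and $B=0$ on the right factor. Take $B_i'=f1_{\{X>x_i\}}$ on the block starting at $x_it$, and take $B'=f$ and $B'=0$ on the left and right empty half-lines. Because of $\chi$, the operator $W$ is negligible unless $\dG(B)/t$ is within $C_f\delta$ of $\int f\kappa$. On the other hand, \eqref{var} and positivity give a law of large numbers in each block for piecewise continuous functions. So in the vector $\Phi_0$, $\dG(B')/t$ concentrates at $\int f\,(A+X)\rho+O(\delta)$.

By \eqref{D} and Proposition \ref{transfer:prp}(a), these two values differ by at most $C_f\delta^{1/2}$. As $\delta$ and $f$ are arbitrary, $\kappa=(A+X)\rho$. Equation \eqref{X} now reads $\mathcal{L}X=x_0+\varepsilon'$. Thus $X=x_0-v$, which proves \eqref{lln}.

\subsection{}\label{step3}
Given a small $\delta_0>0$, choose the block length $L=2^j\ell\in[\delta_0t,2\delta_0t)$ and $a_t=\lceil A_0/\delta_0\rceil L$. We pass to a subsequence along which $L/t\to\delta$.

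Cut $\Psi_t$ at $0$ and $\lfloor\eta t\rfloor$, let $\Phi$ be its three-block form, and use the reference measures given by \eqref{lln}. The measure of the middle block concentrates at $\eta t\rho$, again by additivity of the charges. So \eqref{approx} gives $W\Phi=\Phi_0+o(1)$.

The middle region is $-v(\xi)<x<\eta-v(\xi)$. Up to endpoints, its section at $x$ is the band $J_{-x}$. We may thus apply \eqref{D} with $B=0\oplus1\oplus0$ and $B_i'=1_{J_{u_i}}$, where $-u_i$ is any point of the $i$th rescaled block, and with $B'=0$ on the half-lines. By (iii), the total correlation between the blocks is bounded. Proposition \ref{transfer:prp}(c) now gives
\[
\sum_iS_L(J_{u_i})\leq S(\omega^t_{[0,\eta t)})+C\delta^{1/2}t+o(t).
\]
Choose each $u_i$ so that $S_\ell(J_{u_i})$ is at least its average over the block. Insert \eqref{super}, let $t\to\infty$, and then let $\delta_0\to0$. This proves \eqref{key}.

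\subsection{}
By \eqref{narrow}, the right-hand side of \eqref{key} has lower limit at least $\sy(\rho)$ as $\ell\to\infty$. The entropy per site of $\omega^t$ is bounded in terms of $\nu$ and the period. Subadditivity therefore yields the lower bound in \eqref{ent}. It also yields
\begin{equation}\label{fixed}
\liminf_{t\to\infty}S(\omega^t_{[0,L)})\geq L\,\sy(\rho)
\end{equation}
for every fixed multiple $L$ of the period.

The density matrices on $\HH_I$ with bounded mean particle number form a compact set in the trace norm, on which $S$ is continuous \cite{W}. So limit states $\sigma$ exist, and $s(\sigma)\geq\sy(\rho)$ by \eqref{fixed}.

The densities of the $Q(z^k)$ with $k\neq0$ are bounded, and the particle number is lower semicontinuous. The root density of $\sigma$ is therefore $\rho-c$ for some constant $c\geq0$. Subtracting $c$ does not change the hole density $w-\rho$, which has integral one. At fixed positive hole density, $wh(\rho/w)$ is strictly increasing in $\rho$. Hence the inequalities
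\[
\sy(\rho)\leq s(\sigma)\leq\sy(\rho-c)
\]
force $c=0$ and $s(\sigma)=\sy(\rho)$. By Proposition \ref{yy:prp}, $\sigma$ is a generalized Gibbs state.

Finally, along any subsequence with limit $\sigma$, subadditivity gives
\[
\limsup\ell_t^{-1}S(\omega^t_{[0,\ell_t)})\leq L^{-1}S(\sigma_{[0,L)}).
\]
Letting $L\to\infty$ gives the upper bound in \eqref{ent}. This completes the proof. \qed

\end{document}
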